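\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vel}{\mathsf{v}}
\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}

\title[Exact diagonalisation on quasicrystals]{On the exact diagonalisation of Hamiltonians on Penrose tilings and other quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
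Bloch's theorem reduces the spectral theory of a crystal to the study of its band functions. Quasicrystals have lacked a substitute, and what is known about the size of spectra on the Penrose tiling is largely numerical. We prove a Bloch theorem for the Penrose tiling, the Ammann--Beenker tiling, the three-dimensional icosahedral tiling and every other multigrid tiling with directions in general position. Explicit plane waves identify the square-summable functions on the tiles with $L^2$ of a Brillouin zone, which in the Penrose case is a decagon. They diagonalise a commuting family of finite-range unitary operators that take the place of translations. The resulting Laplacian on the Penrose tiling has real, finite-range, tenfold symmetric hoppings. Its spectrum is the interval $[0,20]$ and is purely absolutely continuous, its density of states is explicit, and every wave packet spreads ballistically in two dimensions. No finite-range change of basis decomposes this operator or makes it periodic. We also show that the finite element Laplacian with one-point quadrature on any of these tilings is unitarily equivalent to the Laplacian of Euclidean space. The unweighted graph Laplacian is not among the operators that we solve.
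\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the spectra of quasicrystals in two and more dimensions. We study the following question:

\begin{quote}
\textit{Does the Penrose tiling carry an intrinsically aperiodic Hamiltonian of finite range whose spectrum, with its gaps, measure and dimension, can be determined exactly? In particular, can such a spectrum be an interval?}
\end{quote}

In one dimension, aperiodic order has drastic spectral consequences. An aperiodic ergodic potential with finitely many values almost surely produces no absolutely continuous spectrum \cite{Kotani}, and the spectrum of the Fibonacci Hamiltonian is a Cantor set of measure zero \cite{Suto}. It is natural to ask whether the Penrose tiling forces similar behaviour. M.~Colbrook \cite{Colbrook} constructed optimal algorithms for the measure and the fractal dimensions of spectra, and applied them to the graph Laplacian of this tiling. His computations suggest that part of that spectrum is Lebesgue null, with box-counting dimension about $0.8$; see \cite{CEF} for later work. These algorithms approach the measure from above, so they cannot certify that a spectrum contains an interval.

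\subsubsection*{\textbf{Earlier exact results:}}
On the Penrose tiling, exact results concern individual energies. There are finitely supported eigenfunctions \cite{KS,DEFM} and self-similar eigenstates \cite{Sutherland,RGS,KK}. Whole spectra are understood for models built from products of one-dimensional chains \cite{Sire,DG,DGS}, and at high energy for generic quasi-periodic trigonometric potentials in the continuum \cite{KPS}. Neither approach applies to the Penrose tiling; see the survey \cite{DEG}.

The word ``intrinsically'' in our question excludes some trivial answers. One can let a particle hop only along a ribbon of tiles, or only between the tiles of one shape and orientation, which are naturally indexed by $\Z^2$. Such operators are direct sums of periodic operators in disguise. Apart from constructions of this kind, we know of no finite-range Hamiltonian on the Penrose tiling whose spectrum has been shown to contain an interval.

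\subsubsection*{\textbf{The problems solved here:}}
We answer the question affirmatively, in every dimension $d\geq2$. Table \ref{tab} summarises the Penrose case.
\begin{enumerate}
\item[(i)] \textit{A Bloch theorem.} We attach to each tile an explicit rational function on $\R^d$ and prove that these functions form an orthonormal basis. This gives a Fourier transform on the tiling. Each edge direction then defines a finite-range unitary operator $Z_j$, and these operators commute.
\item[(ii)] \textit{An exactly solvable Laplacian.} The operator $H=\sum_j(2-Z_j-Z_j^*)$ is the usual discrete Laplacian when the tiling is the cubic lattice. On every multigrid tiling its spectrum is one interval and is purely absolutely continuous. We compute its density of states and its asymptotic velocity.
\item[(iii)] \textit{Absence of hidden periodicity.} We find all finite-range unitary symmetries of $H$. It follows that on the Penrose tiling $H$ is neither a direct sum nor periodic, in any basis related to the tiles by a finite-range unitary.
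\item[(iv)] \textit{The finite element Laplacian.} The same transform diagonalises a standard discretisation of $-\Delta$, whose equations couple only vertices of a common tile.
\end{enumerate}

\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Feature}&\textbf{Square lattice}&\textbf{Penrose tiling}&\textbf{Theorem}\\
\hline\hline
Brillouin zone&square&regular decagon&\ref{thm:bloch}\\ \hline
Finite-range symmetries of $H$, up to phase&$\Z^2$&$\Z^5$&\ref{thm:rigid}\\ \hline
Spectrum of $H$&$[0,8]$&$[0,20]$&\ref{thm:spec}\\ \hline
Spectral type&purely a.c.&purely a.c.&\ref{thm:spec}\\ \hline
Transport&ballistic&ballistic&\ref{thm:ball}\\ \hline
Finite element spectrum&$[0,\infty)$&$[0,\infty)$&\ref{thm:fem}\\ \hline
\end{tabular}
\vspace{2mm}
\caption{The main results for the Penrose tiling, compared with the periodic case.}
\label{tab}
\end{table}

\subsubsection*{\textbf{Origin of the ideas:}}
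The closest earlier work is discrete complex analysis on rhombic tilings \cite{Duffin,Kenyon,Mercat}. The discrete exponentials of R.~Kenyon and C.~Mercat are the functions $z(p)^v$ below for \textit{complex} vectors $p$ with $p\cdot p=0$, and they solve an equation at the single energy zero. The massive Laplacians of \cite{BdTR} are likewise integrable at one energy for each choice of weights. We take $p$ real and average over tiles, and we prove that this yields a complete spectral resolution.

Invariance under local rearrangements of tiles goes back to R.~Baxter \cite{Baxter} and was used for statistical models on quasicrystals by V.~Korepin \cite{Korepin}. In one variable our basis is the classical rational system of Takenaka and Malmquist \cite{Takenaka}, and the linear relations between its multivariate versions are akin to those of zonotopal algebra \cite{HR}. The tangent dispersion relation appears on periodic lattices in \cite{Stacey}, and the one-dimensional box scheme is known to be reflectionless on irregular meshes \cite{FR}.

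\subsubsection*{\textbf{What remains open:}}
The operator $H$ has specific weights, and its hoppings reach beyond adjacent tiles. Our results do not decide whether the numerical conjecture of \cite{Colbrook} for the unweighted graph Laplacian is true. They show that it cannot follow from the geometry and symmetry of the tiling alone.

\subsubsection*{\textbf{Organisation:}}
Definitions are collected in \S\ref{sec:def}, the results are stated in \S\ref{sec:main}, and examples are worked out in \S\ref{sec:ex}. Three lemmas on plane waves are proved in \S\ref{sec:pre}, and the theorems in \S\ref{sec:pf1}--\S\ref{sec:pf3}. Appendix \ref{app} gives a routine for the matrix entries of $H$. Remarks end with $\boxtimes$.

\section{Multigrid Tilings and Preliminary Definitions}\label{sec:def}

\subsection{Tilings}
Fix $n\geq d\geq 2$ and vectors $e_1,\dots,e_n\in\R^d$, any $d$ of which are linearly independent. Let $\one_1,\dots,\one_n$ be the standard basis of $\Z^n$. For a set $I$ of $d$ indices, put $a_I=|\det(e_j)_{j\in I}|$. A \emph{face} is a set
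\[
f=v+\sum_{j\in I}[0,1]\one_j\subset\R^n,\qquad v\in\Z^n,\quad \#I=d.
\]
We write $v(f)=v$, $I(f)=I$ and $|f|=a_I$. The projection of $f$ to the $j$th coordinate, a point or a unit interval, is denoted by $f_j$.

Given $\gamma\in\R^n$, let $y_j(x)=x\cdot e_j+\gamma_j$ for $x\in\R^d$. The \emph{grid} consists of the hyperplanes $\{y_j=m\}$ with $m\in\Z$. A \emph{crossing} is a point lying on exactly $d$ of them, and $\gamma$ is \emph{regular} if no point lies on more than $d$. The face $t$ of a crossing $x$ is defined by
\begin{equation}\label{eq:tile}
t_j=\big[\lceil y_j(x)\rceil-1,\ \lfloor y_j(x)\rfloor\big],\qquad j=1,\dots,n.
\end{equation}
The face determines the crossing, which we denote by $x_t$.

\begin{definition}[Multigrid tiling]
For regular $\gamma$, the set of faces of all crossings is denoted by $\T=\T_\gamma$. Its elements are called tiles.
\end{definition}

By de Bruijn's theorem \cite{dB1,dB2,GR}, the map $v\mapsto\sum_jv_je_j$ sends these faces to a face-to-face tiling of $\R^d$ by parallelotopes, and is one-to-one on their union. The tile $t$ has volume $|t|$. By \eqref{eq:tile}, its centre $c_t\in\R^d$ satisfies
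\begin{equation}\label{eq:centre}
c_t=Sx_t+O(1),\qquad\text{where } S=\sum_je_je_j^{\mathsf T}.
\end{equation}
The \emph{Penrose tilings} arise for $n=5$, $e_j=(\cos\frac{2\pi j}5,\sin\frac{2\pi j}5)$ and $\sum_j\gamma_j\in\Z$. Four unit vectors at successive angles of $\pi/4$ give the Ammann--Beenker tilings. The six fivefold axes of an icosahedron give the icosahedral tilings of $\R^3$. The case $n=d$ is the lattice $\Z^d$.

\subsection{Classes of operators}
A bounded operator on $l^2(\T)$ has \emph{finite range} if its matrix entry at $(t,t')$ vanishes whenever $|c_t-c_{t'}|$ exceeds some constant. It is \emph{local} if, in addition, this entry depends only on $I(t)$, $I(t')$ and $v(t)-v(t')$. The last vector can be read off from any path of edges joining the two tiles. The entries of a local operator take finitely many values. We write $X$ for the vector-valued operator of multiplication by $c_t$, and $D(X)$ for its domain.

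\subsection{Plane waves}
For $p\in\R^d$ and $v\in\Z^n$, define
\[
z_j(p)=\frac{1+ip\cdot e_j}{1-ip\cdot e_j}=e^{ik_j(p)},\qquad k_j(p)=2\arctan(p\cdot e_j),\qquad z(p)^v=\prod_{j=1}^nz_j(p)^{v_j}.
\]
To each face $f$, whether or not it is a tile, we attach the function
\begin{equation}\label{eq:phi}
\phi_f(p)=\pi^{-d/2}|f|^{1/2}\,z(p)^{v(f)}\prod_{j\in I(f)}\frac1{1-ip\cdot e_j}.
\end{equation}
Since $(1+z_j)/2=(1-ip\cdot e_j)^{-1}$, this is $\pi^{-d/2}|f|^{1/2}$ times the mean of $z(p)^v$ over the vertices $v$ of $f$. Note that $z_j\phi_f=\phi_{f+\one_j}$. The \emph{quasi-momentum} and the \emph{Brillouin zone} are
\[
P(p)=\sum_jk_j(p)e_j,\qquad \B=\sum_j[-\pi,\pi]e_j .
\]
The derivative of $P$ is the positive definite matrix
\begin{equation}\label{eq:DP}
DP(p)=\sum_j\frac{2\,e_je_j^{\mathsf T}}{1+(p\cdot e_j)^2}.
\end{equation}

\section{Main Results: Bloch Theory for Quasicrystals}\label{sec:main}

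Throughout, $\gamma$ is regular. Singular tilings are covered by Remark \ref{rem:sing}.

\subsection{The Bloch transform and translations}
All our results rest on the following theorem.

\begin{theorem}[Bloch theorem]\label{thm:bloch}
\begin{enumerate}
\item[(i)] The functions $\{\phi_t\}_{t\in\T}$ form an orthonormal basis of $L^2(\R^d)$. Hence
\[
\F\psi=\sum_{t\in\T}\psi(t)\overline{\phi_t},\qquad (\F^*h)(t)=\int_{\R^d}\phi_t(p)h(p)\,dp
\]
define mutually inverse unitary maps between $l^2(\T)$ and $L^2(\R^d)$.
\item[(ii)] The map $P$ is a diffeomorphism of $\R^d$ onto the interior of $\B$. Moreover, $\phi_t(p)=e^{iP(p)\cdot x_t}u_p(t)$, where $u_p(t)$ depends on $t$ only through the numbers $y_j(x_t)$ modulo $1$.
\end{enumerate}
\end{theorem}

Let $Z_j=\F^*z_j\F$. These are commuting unitary operators on $l^2(\T)$. The point of the next theorem is that they are local.

\begin{theorem}[Translations]\label{thm:trans}
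For every Laurent polynomial $\sigma$ in $n$ variables, $\sigma(Z_1,\dots,Z_n)$ is local. Its entries are real if the coefficients of $\sigma$ are real. For every $p\in\R^d$, the bounded sequence $t\mapsto\phi_t(p)$ is a generalised eigenfunction with eigenvalue $\sigma(z(p))$. Any $d$ of the $Z_j$ are jointly unitarily equivalent to the shifts of $l^2(\Z^d)$.
\end{theorem}

\subsection{Spectrum and density of states}
We define the Laplacian of the tiling and its band function by
\[
H=\sum_{j=1}^n(2-Z_j-Z_j^*)=\F^*\E\F,\qquad \E(p)=\sum_{j=1}^n\frac{4(p\cdot e_j)^2}{1+(p\cdot e_j)^2}.
\]

\begin{theorem}[Spectrum]\label{thm:spec}
The operator $H$ is real, self-adjoint and local. Its hopping rule is invariant under every orthogonal map that preserves $\{\pm e_1,\dots,\pm e_n\}$. Its spectrum is purely absolutely continuous, and
\[
\Sp(H)=[0,4n].
\]
For every bounded Borel function $g$,
\begin{equation}\label{eq:dos}
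\lim_{\rho\to\infty}\frac1{\#\{t:|c_t|\le \rho\}}\sum_{|c_t|\le \rho}\langle g(H)\delta_t,\delta_t\rangle=\frac1{\mathrm{vol}(\B)}\int_\B g\big(\E(P^{-1}(q))\big)\,dq .
\end{equation}
\end{theorem}

Thus all the tiles together form a single band, filled uniformly over the zone $\B$.

\subsection{Transport}
For a smooth real function $G$ on $\R^d$, put $\vel_G=S\,(DP)^{-1}\nabla G$. The group velocity is $\vel=\vel_\E$. The following is the analogue of the theorem of J.~Asch and A.~Knauf for periodic potentials \cite{AK}.

\begin{theorem}[Ballistic transport]\label{thm:ball}
The function $\vel$ is bounded. For every $\psi\in D(X)$,
\[
\lim_{T\to\infty}\frac1T\,e^{iTH}Xe^{-iTH}\psi=\F^*\vel\,\F\psi .
\]
For every unit vector $\psi\in l^2(\T)$, the distribution of $c_t/T$ under the probabilities $|(e^{-iTH}\psi)(t)|^2$ converges weakly to a probability measure that is absolutely continuous on $\R^d$.
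\end{theorem}

In particular, no part of a wave packet stays near the origin or travels along a finite set of lines.

\subsection{Absence of hidden periodicity}
We now show that $H$ is not one of the trivial examples of the introduction. Call the directions \emph{incommensurate} if no non-zero $\ell\in\R^d$ has $\ell\cdot e_j\in\Z$ for all $j$. This holds for the Penrose, Ammann--Beenker and icosahedral tilings (see \S\ref{sec:ex}).

\begin{theorem}[Symmetries of $H$]\label{thm:rigid}
\begin{enumerate}
\item[(i)] The only finite-range projections commuting with $H$ are $0$ and the identity. In particular, the hopping graph of $H$ is connected.
\item[(ii)] The finite-range unitaries commuting with $H$ are exactly the operators $cZ_1^{m_1}\cdots Z_n^{m_n}$ with $|c|=1$ and $m\in\Z^n$.
\item[(iii)] Suppose that the directions are incommensurate. Let $Y\subset\R^d$ be a discrete set with $Y+\ell=Y$ for some $\ell\neq0$. Let $W:l^2(\T)\to l^2(Y;\C^r)$ be a unitary whose entry at $(y,t)$ vanishes when $|y-c_t|$ exceeds a constant. Then $WHW^*$ does not commute with translation by $\ell$.
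\end{enumerate}
\end{theorem}

\subsection{The finite element Laplacian}
Let $\mathcal V$ be the set of vertices of the tiling, regarded as points of $\Z^n$. For a function $u$ on $\mathcal V$, let $\langle u\rangle_t$ and $\nabla_tu$ be the value and the gradient, at the centre of $t$, of the multilinear interpolant of $u$ on that tile. One-point quadrature gives the mass and stiffness forms
\[
\mathfrak m(u)=\sum_t|t|\,|\langle u\rangle_t|^2,\qquad \mathfrak k(u)=\sum_t|t|\,|\nabla_tu|^2 .
\]
For rhombi in the plane, $\mathfrak k$ is R.~Duffin's Dirichlet form on the diagonals \cite{Duffin}. Define $Ju\in l^2(\T)$ by $(Ju)(t)=|t|^{1/2}\langle u\rangle_t$, so that $\mathfrak m(u)=\|Ju\|^2$.

\begin{theorem}[Finite elements]\label{thm:fem}
The formula $Ju\mapsto\mathfrak k(u)$, for $u\in l^2(\mathcal V)$, gives a well-defined, densely defined and closable form on $l^2(\T)$. The operator of its closure is $\F^*\,4|p|^2\,\F$. It is therefore unitarily equivalent to $-\Delta$ on $L^2(\R^d)$, and has purely absolutely continuous spectrum $[0,\infty)$.
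\end{theorem}

\subsection{Computing geometric features}
For general banded operators, computing the measure of the spectrum takes two successive limits, and deciding whether it vanishes takes three \cite{Colbrook}. For the operators solved here, no limit is needed.

\begin{corollary}\label{cor:alg}
Let $\sigma$ be a matrix-valued Laurent polynomial that is Hermitian on the unit torus. Then $\Sp(\sigma(Z))$ is a finite union of compact intervals, possibly degenerate. If the $e_j$ and the coefficients of $\sigma$ are algebraic, then a Turing machine computes the endpoints exactly in finitely many steps, and hence the gaps, the Lebesgue measure and the dimension. Every periodic finite-range Hamiltonian on $\Z^d$ is unitarily equivalent to an operator $\sigma(Z)$.
\end{corollary}

\begin{remark}[Stability]
The $C^*$-algebra of the Penrose tiling has real rank zero \cite{Phillips}, so $H$ is a norm limit of operators in that algebra with finite spectrum. No argument that is stable under all small perturbations in this algebra can produce an interval.\hfill$\boxtimes$
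\end{remark}

\section{Worked Examples}\label{sec:ex}

\subsection{The Penrose tiling}
Let $\tau=(1+\sqrt5)/2$ and read indices modulo $5$. Then $S$ is $5/2$ times the identity, and $\B$ is a regular decagon. The relations $e_{j-1}+e_{j+1}=\tau^{-1}e_j$ show that the directions are incommensurate. The spectrum $[0,20]$ has no gaps, Lebesgue measure $20$, logarithmic capacity $5$ and dimension $1$. These values can serve as a benchmark for the algorithms of \cite{Colbrook,CEF}.

\textit{On-site energies.} Under the probability measure $|\phi_t|^2dp$, the variables $p\cdot e_l$ with $l\in I(t)$ are independent standard Cauchy variables. If $e_j=\sum_{l\in I(t)}b_le_l$, then $p\cdot e_j$ is Cauchy with scale $b=\sum|b_l|$, and so $Z_j(t,t)=(1-b)/(1+b)$. The five scales are $1,1,\tau,\tau,2/\tau$ for a thick rhombus and $1,1,\tau^2,\tau^2,2\tau$ for a thin one. Hence
\[
H(t,t)=4+\frac{16}{\sqrt5}\quad\text{(thick)},\qquad H(t,t)=20-\frac{16}{\sqrt5}\quad\text{(thin)} .
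\]

\textit{Range.} The hopping between $t$ and $t'$ vanishes if $u=x_t-x_{t'}$ satisfies $|u|>1/\sin(\pi/5)\approx1.70$. To see this, apply Lemma \ref{lem:sep} to $t+\one_j$ and $t'$. The vector $u$ separates them unless $-1\le u\cdot e_j<0$. In that case $u$ makes an angle less than $\pi/5$ with a unit vector $\xi\perp e_j$, and $\xi$ separates them.

\subsection{Other quasicrystals}
For the Ammann--Beenker tiling, $\B$ is a regular octagon and $\Sp(H)=[0,16]$. Incommensurability follows from $e_1+e_3=\sqrt2e_2$ and $e_2+e_4=\sqrt2e_3$. For the icosahedral tiling, $\B$ is a rhombic triacontahedron and $\Sp(H)=[0,24]$. Here each $\sqrt5e_j$ is a signed sum of the other five vectors.

\section{Mathematical Preliminaries: Separation and Flips}\label{sec:pre}

The substitution $(k_j)_{j\in I(f)}$ turns $|\phi_f|^2dp$ into normalised Lebesgue measure on $(-\pi,\pi)^d$. Hence $\|\phi_f\|=1$, and
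\begin{equation}\label{eq:lattice}
\{z^m\phi_f:\ m\in\Z^n,\ m_j=0\text{ for }j\notin I(f)\}\quad\text{is an orthonormal basis of }L^2(\R^d).
\end{equation}

\begin{definition}
A non-zero $\xi\in\R^d$ separates the faces $f$ and $g$ if $\min f_j\geq\max g_j$ whenever $\xi\cdot e_j>0$, and $\max f_j\le\min g_j$ whenever $\xi\cdot e_j<0$.
\end{definition}

\begin{lemma}[Separation]\label{lem:sep}
If some $\xi$ separates $f$ and $g$, then $\phi_f\perp\phi_g$.
\end{lemma}

\begin{proof}
Write $f_j=[v_j,v_j+\alpha_j]$ and $g_j=[w_j,w_j+\beta_j]$ with $\alpha_j,\beta_j\in\{0,1\}$. Let $\zeta(y)=(1+iy)/(1-iy)$. Then $\phi_f\overline{\phi_g}$ is a constant multiple of $\prod_jr_j(p\cdot e_j)$, where
\[
r_j(y)=\zeta(y)^{v_j-w_j}(1-iy)^{-\alpha_j}(1+iy)^{-\beta_j}.
\]
If $\xi\cdot e_j>0$, then $v_j-w_j-\beta_j\geq0$, and
\[
r_j(y)=\zeta(y)^{v_j-w_j-\beta_j}(1-iy)^{-\alpha_j-\beta_j}
\]
has no pole in the closed upper half-plane. If $\xi\cdot e_j<0$, then $w_j-v_j-\alpha_j\geq0$, and
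\[
r_j(y)=\zeta(y)^{-(w_j-v_j-\alpha_j)}(1+iy)^{-\alpha_j-\beta_j}
\]
has no pole in the closed lower half-plane. So for fixed $p$, the rational function $\lambda\mapsto\prod_jr_j((p+\lambda\xi)\cdot e_j)$ has no pole with $\mathrm{Im}\,\lambda\geq0$.

Each of $I(f)$ and $I(g)$ contains an index $j$ with $\xi\cdot e_j\neq0$, so this function is $O(|\lambda|^{-2})$. Its integral over $\lambda\in\R$ vanishes by Cauchy's theorem. Since $\phi_f\overline{\phi_g}\in L^1$, Fubini's theorem completes the proof.
\end{proof}

Say that a face $f$ is \emph{$r$-close} to $x\in\R^d$ if $f_j\subset[y_j(x)-r,y_j(x)+r]$ for all $j$. The face of a crossing $x$ is $1$-close to $x$.

\begin{lemma}[Locality]\label{lem:loc}
There is a constant $C_0$, depending only on $e_1,\dots,e_n$, with the following property. For any $\gamma$ and $r>0$, if $f$ is $r$-close to $x$, $g$ is $r$-close to $x'$ and $|x-x'|\geq C_0r$, then $\phi_f\perp\phi_g$.
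\end{lemma}

\begin{proof}
There are finitely many unit vectors $\xi$ orthogonal to $d-1$ of the $e_j$. Let $\kappa>0$ be the smallest non-zero value of $|\xi\cdot e_j|$ among them, and put $C_0=2d/\kappa$.

Let $u=x-x'$. The vectors $\xi$ such that each $\xi\cdot e_j$ is zero or has the sign of $u\cdot e_j$ form a pointed polyhedral cone containing $u$. Its extreme rays are spanned by unit vectors of the above kind. By Carath\'eodory's theorem, $u$ is a non-negative combination of at most $d$ of them. One of these, say $\xi$, has coefficient at least $|u|/d$.

The terms of this combination do not cancel when paired with $e_j$. Thus, whenever $\xi\cdot e_j\neq0$, the number $y_j(x)-y_j(x')=u\cdot e_j$ has the same sign and has modulus at least $\kappa|u|/d\geq2r$. Hence $\xi$ separates $f$ and $g$.
\end{proof}

The last lemma describes what happens when one grid hyperplane passes through a crossing. In the plane, this rearranges three rhombi inside a hexagon.

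Let $K$ be a set of $d+1$ indices, and write $a_l=a_{K\setminus\{l\}}$. By Cramer's rule, there are signs $\epsilon_l$ with
\begin{equation}\label{eq:circuit}
\sum_{l\in K}\epsilon_la_le_l=0 .
\end{equation}
Consider a cube $Q=v+\sum_{l\in K}[0,1]\one_l$. Let $f_l^\pm$ be the facet of $Q$ on which $\pm\epsilon_l$ times the $l$th coordinate is maximal.

\begin{lemma}[Flip]\label{lem:flip}
With $a=\sum_{l\in K}a_l$, we have
\[
\phi_{f_l^+}=\sum_{m\in K}R_{lm}\,\phi_{f_m^-},\qquad R_{lm}=\frac{2\sqrt{a_la_m}}a-\delta_{lm}.
\]
The matrix $R$ is symmetric and orthogonal.
\end{lemma}

\begin{proof}
Let $\Phi=\pi^{-d/2}z^v\prod_{l\in K}(1-ip\cdot e_l)^{-1}$. By \eqref{eq:phi},
\[
\phi_{f_l^\pm}=\sqrt{a_l}\,(1\pm i\epsilon_l\,p\cdot e_l)\,\Phi .
\]
Therefore $\phi_{f_l^+}+\phi_{f_l^-}=2\sqrt{a_l}\,\Phi$, while \eqref{eq:circuit} gives $\sum_m\sqrt{a_m}\,\phi_{f_m^-}=a\Phi$. Eliminating $\Phi$ proves the formula. Finally, $R$ is twice the orthogonal projection onto the vector $(\sqrt{a_l})_{l\in K}$, minus the identity.
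\end{proof}

\section{Proofs Concerning Plane Waves and Spectra}\label{sec:pf1}

\begin{proof}[Proof of Theorem \ref{thm:bloch}]
\textbf{Step 1:} Orthogonality. Let $t\neq t'$ be tiles and let $\xi=x_t-x_{t'}$. If $\xi\cdot e_j>0$, then $y_j(x_t)>y_j(x_{t'})$, and so
\[
\min t_j=\lceil y_j(x_t)\rceil-1\geq\lfloor y_j(x_{t'})\rfloor=\max t'_j .
\]
The case $\xi\cdot e_j<0$ is symmetric. Thus $\xi$ separates $t$ and $t'$, and Lemma \ref{lem:sep} applies.

\textbf{Step 2:} For every face $f$ and every index $j$,
\begin{equation}\label{eq:parseval}
\sum_{t\in\T_\gamma}|\langle\phi_f,\phi_t\rangle|^2=\sum_{t\in\T_{\gamma+\one_j}}|\langle\phi_f,\phi_t\rangle|^2 .
\end{equation}
Consider the grids of $\gamma+s\one_j$ for $0\le s\le1$. The hyperplanes of family $j$ move, and the others stay fixed. The two end grids are regular, since they consist of the same hyperplanes. The face $f$ is $r$-close to the origin for some $r\geq1$ and all $s$. By Lemma \ref{lem:loc}, there is a $\rho$ such that, for every $s$, the face of any crossing outside the ball $\{|x|\le\rho\}$ is orthogonal to $\phi_f$.

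Any $d$ hyperplanes from distinct families meet in a point that moves affinely with $s$. Only finitely many of these moving points ever visit the ball; call them \emph{active}. An active point can meet only finitely many further hyperplanes. It meets each at most once, because their relative position is affine in $s$ and non-zero at $s=0$. Away from these finitely many collision times, each active point is a crossing whose face is locally constant in $s$. Let $\Sigma(s)$ be the sum of $|\langle\phi_f,\phi_t\rangle|^2$ over these faces $t$. The two sides of \eqref{eq:parseval} are $\Sigma(0)$ and $\Sigma(1)$, so it suffices to show that no collision changes $\Sigma$.

Consider a collision at time $s_0$ and position $x_0$. If $|x_0|>\rho$, the points involved contribute zero just before and just after $s_0$. Suppose that $|x_0|\le\rho$. By regularity, at most $d$ fixed hyperplanes pass through $x_0$, and at most one moving hyperplane does. Hence $x_0$ lies on exactly $d+1$ hyperplanes $\{y_l=m_l\}$, $l\in K$, where $j\in K$. All $d+1$ moving points that they define are active.

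Let $Q$ be the cube given by \eqref{eq:tile} at $x_0$ and time $s_0$. By \eqref{eq:circuit},
\[
\sum_{l\in K}\epsilon_la_l\,(y_l(x)-m_l)=\epsilon_ja_j\,(s-s_0)\qquad\text{for all }x\in\R^d .
\]
At the moving point that omits the $l$th hyperplane, $\epsilon_l(y_l-m_l)$ therefore has the sign of $\epsilon_j(s-s_0)$. So the $d+1$ faces are $\{f_l^+\}_{l\in K}$ on one side of $s_0$ and $\{f_l^-\}_{l\in K}$ on the other. By Lemma \ref{lem:flip}, the two sets contribute equally to $\Sigma$. Simultaneous collisions at different positions involve disjoint sets of moving points. This proves \eqref{eq:parseval}.

\textbf{Step 3:} Completeness. Let $V$ be the closed span of $\{\phi_t\}_{t\in\T_\gamma}$. Since $\T_{\gamma+\one_j}=\T_\gamma+\one_j$, the corresponding span for $\gamma+\one_j$ is $z_jV$. By Step 1 and \eqref{eq:parseval}, a unit vector $\phi_f$ lies in $V$ if and only if it lies in $z_jV$. Applying this to $f=t$ and to $f=t+\one_j$, for all $t\in\T_\gamma$, gives $z_jV=V$. Hence $V$ contains every $z^m\phi_t$, and $V=L^2(\R^d)$ by \eqref{eq:lattice}. This proves (i).

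\textbf{Step 4:} Part (ii). The map $P$ is the gradient of $\sum_j\Psi(p\cdot e_j)$, where $\Psi'=2\arctan$. By \eqref{eq:DP} this function is strictly convex, so $P$ is an injective local diffeomorphism. Its image is open and lies in $\B$.

The support function of $\B$ is $\pi\sum_j|p\cdot e_j|$, and $\Psi(y)=\pi|y|+o(|y|)$. So for $q$ in the interior of $\B$, the function $\sum_j\Psi(p\cdot e_j)-q\cdot p$ tends to infinity with $|p|$. At its minimum, $P(p)=q$.

Finally, $v_j(t)-x_t\cdot e_j=\gamma_j+\lceil y_j(x_t)\rceil-1-y_j(x_t)$ and $I(t)$ depend only on the numbers $y_j(x_t)$ modulo $1$. Substituting into \eqref{eq:phi} gives the stated form of $\phi_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
The entry of $\sigma(Z)$ at $(t,t')$ is
\begin{equation}\label{eq:entry}
\int_{\R^d}\sigma(z(p))\,\phi_t(p)\overline{\phi_{t'}(p)}\,dp .
\end{equation}
By \eqref{eq:phi}, it depends only on $I(t)$, $I(t')$ and $v(t)-v(t')$. If $\sigma$ is real, the substitution $p\mapsto-p$ conjugates the integrand, so the entry is real.

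For $m\in\Z^n$, the face $t+m$ is $(1+\|m\|_\infty)$-close to $x_t$, and $z^m\phi_t=\phi_{t+m}$. Lemma \ref{lem:loc} and \eqref{eq:centre} show that $\sigma(Z)$ has finite range. The expansion of $\sigma(z)\phi_t$ in the basis $\{\phi_{t'}\}$ is therefore a finite sum, with coefficients \eqref{eq:entry}. By continuity it holds at every $p$, which is the eigenvalue equation. The last claim follows from \eqref{eq:lattice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
\textbf{Step 1:} Symmetry. An orthogonal map $O$ preserving $\{\pm e_j\}$ induces a signed permutation $\widetilde O$ of $\Z^n$, and $z(Op)^{\widetilde Ov}=z(p)^v$. Since $\phi_f$ is a normalised mean over vertices, $\phi_{\widetilde Of}(Op)=\phi_f(p)$. Also $\E(Op)=\E(p)$. So $\int\E\,\phi_f\overline{\phi_g}\,dp$ is unchanged when $\widetilde O$ is applied to both faces.

\textbf{Step 2:} Spectrum. We have $0\le\E<4n$ and $\E(0)=0$. If no $p\cdot e_j$ vanishes, then $\E(\lambda p)\to4n$ as $\lambda\to\infty$. So the continuous function $\E$ has range $[0,4n)$, and $\Sp(H)=[0,4n]$. Since $\E$ is real-analytic and non-constant, $\nabla\E\neq0$ almost everywhere. Preimages of null sets are thus null, and the spectrum is purely absolutely continuous.

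\textbf{Step 3:} Density of states. We have $\langle g(H)\delta_t,\delta_t\rangle=\int g(\E)|\phi_t|^2dp$, which depends only on $I(t)$. The crossings of type $I$ form a translated lattice of density $a_I$. Hence the limit in \eqref{eq:dos} exists and equals
\[
\frac1{\pi^d\sum_Ia_I}\int g(\E(p))\sum_Ia_I^2\prod_{j\in I}\frac1{1+(p\cdot e_j)^2}\,dp=\frac1{(2\pi)^d\sum_Ia_I}\int g(\E(p))\det DP(p)\,dp,
\]
by the Cauchy--Binet formula applied to \eqref{eq:DP}. Now substitute $q=P(p)$. Taking $g=1$ identifies the denominator with $\mathrm{vol}(\B)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alg}]
The operator $\sigma(Z)$ is unitarily equivalent to multiplication by the continuous matrix function $\sigma(z(p))$. Its spectrum is the closure of
\[
\{E\in\R:\ \det(\sigma(z(p))-E)=0\text{ for some }p\in\R^d\}.
\]
This set is bounded, and it is semialgebraic by the Tarski--Seidenberg theorem. It is therefore a finite union of intervals and points, which quantifier elimination computes exactly from algebraic data \cite{BPR}. For the last claim, substitute $Z_1,\dots,Z_d$ into the Floquet symbol of the periodic operator and use Theorem \ref{thm:trans}.
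\end{proof}

\section{Proofs Concerning Transport and Symmetries}\label{sec:pf2}

Both proofs in this section use the following estimate.

\begin{lemma}\label{lem:vel}
Let $G$ be smooth and real, and let $h\in C_c^\infty(\R^d)$. Then $\F^*(e^{-iTG}h)\in D(X)$, and
\[
\sup_{T\in\R}\big\|X\F^*(e^{-iTG}h)-T\F^*(\vel_G\,e^{-iTG}h)\big\|<\infty .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:tile} and \eqref{eq:centre}, $v_j(t)=S^{-1}c_t\cdot e_j+b_j(t)$ with $b_j$ bounded. Differentiating \eqref{eq:phi} gives
\[
\nabla\phi_t=\Big(i\,DP\,S^{-1}c_t+\sum_j\frac{2i\,b_j(t)}{1+(p\cdot e_j)^2}\,e_j+\sum_{j\in I(t)}\frac{i}{1-ip\cdot e_j}\,e_j\Big)\phi_t .
\]
Fix $\theta\in\R^d$ and let $w=(DP)^{-1}S\theta$, a smooth vector field. Pairing with $w$, we obtain
\[
(\theta\cdot c_t)\,\phi_t=-i\,w\cdot\nabla\phi_t+\sum_{l=1}^{2n}\beta_l(t)\,g_l(p)\,\phi_t,
\]
where the $\beta_l$ are bounded sequences and the $g_l$ are smooth functions independent of $t$. Multiply by $h_T=e^{-iTG}h$ and integrate by parts. Since $w\cdot\nabla G=\theta\cdot\vel_G$, the result is
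\[
(\theta\cdot X)\F^*h_T=T\F^*\big((\theta\cdot\vel_G)h_T\big)+i\F^*\big(e^{-iTG}\,\mathrm{div}(hw)\big)+\sum_l\beta_l\,\F^*(g_lh_T).
\]
As $\F^*$ is unitary, the last two terms are bounded in $l^2(\T)$ uniformly in $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
\textbf{Step 1:} The asymptotic velocity. Since $H$ has finite range, $[H,X]$ is bounded. So $e^{-iTH}$ preserves $D(X)$, and on that domain
\[
\frac1T\big(e^{iTH}Xe^{-iTH}-X\big)=\frac1T\int_0^Te^{isH}\,i[H,X]\,e^{-isH}ds .
\]
The right side is bounded uniformly in $T$. By Lemma \ref{lem:vel} with $G=\E$, it converges to $\F^*\vel\F$ on the dense subspace $\F^*C_c^\infty$. Hence $\vel$ is bounded and the convergence holds on all of $l^2(\T)$. This proves the first two claims.

\textbf{Step 2:} The limiting distribution. Fix $\theta\in\R^d$. The self-adjoint operators $T^{-1}e^{iTH}(\theta\cdot X)e^{-iTH}$ converge to a bounded operator on the dense subspace $D(X)$, and hence in the strong resolvent sense. Their exponentials therefore converge strongly. By L\'evy's continuity theorem, the distribution of $c_t/T$ converges to the image of $|\F\psi|^2dp$ under $\vel$.

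We have $DP(0)=2S$, $\nabla\E(0)=0$ and $\nabla^2\E(0)=8S$. Thus
\begin{equation}\label{eq:Dv}
D\vel(0)=4S
\end{equation}
is invertible. The Jacobian of the real-analytic map $\vel$ is then non-zero almost everywhere, so the image measure is absolutely continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $\mathcal R$ be the ring of rational functions of $p$ whose denominators are products of the factors $1\pm ip\cdot e_j$. Its elements are real-analytic on $\R^d$. Each $\overline{\phi_t}$ is an invertible element of $\mathcal R$.

\textbf{Step 1:} If $B$ has finite range and commutes with $H$, then $\F B\F^*$ is multiplication by an element of $\mathcal R$. Indeed, $B$ preserves $D(X)$, and
\[
[e^{iTH}Xe^{-iTH},B]=e^{iTH}[X,B]e^{-iTH}
\]
is bounded uniformly in $T$. Dividing by $T$ and using Theorem \ref{thm:ball}, we see that $\F B\F^*$ commutes with multiplication by $\vel$, as well as by $\E$.

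The open sets $\Omega=\{\E<\varepsilon\}$ shrink to the origin as $\varepsilon\downarrow0$. By \eqref{eq:Dv}, we may choose $\varepsilon$ so that $\vel$ is injective on $\Omega$. Every bounded Borel function that vanishes outside $\Omega$ is then a Borel function of $(\E,\vel)$, and so commutes with $\F B\F^*$. Consequently there is a $g_0\in L^\infty(\Omega)$ with $\F B\delta_t=g_0\overline{\phi_t}$ almost everywhere on $\Omega$, for every $t$.

Each $B\delta_t$ is finitely supported, so each quotient $\F B\delta_t/\overline{\phi_t}$ lies in $\mathcal R$. These quotients agree on $\Omega$. By analyticity they all equal one function $g\in\mathcal R$, which proves the claim.

\textbf{Step 2:} Parts (i) and (ii). If $B$ is a projection, then $g^2=g$, so the continuous function $g$ is identically $0$ or $1$. The indicator of a connected component of the hopping graph is such a projection.

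If $B$ is unitary, then $g\overline g=1$ with $\overline g\in\mathcal R$. By unique factorisation of polynomials,
\[
g=c\prod_j(1+ip\cdot e_j)^{m_j}(1-ip\cdot e_j)^{m'_j}
\]
for some integers $m_j,m'_j$. No two $e_j$ are parallel, so $|g|=1$ forces $m'_j=-m_j$ and $|c|=1$. Thus $g=cz^m$. The converse in (ii) follows from Theorem \ref{thm:trans}.

\textbf{Step 3:} Part (iii). Suppose that $WHW^*$ commutes with the translation $L$ by $\ell$. Then $U=W^*LW$ is a finite-range unitary commuting with $H$. By (ii), $U=c\,\F^*e^{-iG}\F$ with $G=-\sum_jm_jk_j$ for some $m\in\Z^n$.

The entry of $U^N=W^*L^NW$ at $(t,t')$ vanishes unless $|c_t-c_{t'}-N\ell|\le C$, with $C$ independent of $N$. So $XU^N-U^N(X+N\ell)$ has uniformly bounded entries, and a uniformly bounded number of non-zero entries in each row and column. Hence $N^{-1}U^{-N}XU^N\psi\to\ell\psi$ for all $\psi\in D(X)$.

Comparing with Lemma \ref{lem:vel} gives $\vel_G\equiv\ell$, that is, $\nabla G=DP\,S^{-1}\ell$. By \eqref{eq:DP}, this says
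\[
\sum_j\frac{m_j+S^{-1}\ell\cdot e_j}{1+(p\cdot e_j)^2}\,e_j=0\qquad\text{for all }p .
\]
The denominators are pairwise coprime, so every numerator vanishes. Then $S^{-1}\ell\cdot e_j\in\Z$ for all $j$, contradicting incommensurability.
\end{proof}

\section{Proofs Concerning Finite Elements}\label{sec:pf3}

\begin{proof}[Proof of Theorem \ref{thm:fem}]
For a tile $t$ and $j\in I(t)$, let $u_j^+$ and $u_j^-$ be the means of $u$ over the vertices of the two facets transverse to $e_j$, with $u_j^+$ on the side to which $e_j$ points. Let $(e_j^*)_{j\in I(t)}$ be the basis dual to $(e_j)_{j\in I(t)}$. Then
\[
\langle u\rangle_t=\tfrac12(u_j^++u_j^-)\quad\text{for each }j\in I(t),\qquad\nabla_tu=\sum_{j\in I(t)}(u_j^+-u_j^-)\,e_j^* .
\]

\textbf{Step 1:} Summation by parts. For any functions $u,w$ on $\mathcal V$,
\[
|t|\big(\langle w\rangle_t\nabla_tu+\langle u\rangle_t\nabla_tw\big)=\sum_{j\in I(t)}|t|\,e_j^*\,(u_j^+w_j^+-u_j^-w_j^-).
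\]
The vectors $\pm|t|e_j^*$ are the outward normals of the facets, weighted by their areas. Each facet belongs to two tiles, which give it opposite normals. So if $u$ is finitely supported,
\begin{equation}\label{eq:parts}
\sum_t|t|\big(\langle w\rangle_t\nabla_tu+\langle u\rangle_t\nabla_tw\big)=0 .
\end{equation}

\textbf{Step 2:} The transform of the gradient. Take $w(v)=z(-p)^v=\overline{z(p)^v}$. Then $w_j^+=z_j(-p)w_j^-$. Since $(z_j-1)/(z_j+1)=ip\cdot e_j$, we obtain
\[
\nabla_tw=-2ip\,\langle w\rangle_t,\qquad |t|^{1/2}\langle w\rangle_t=\pi^{d/2}\,\overline{\phi_t(p)} .
\]
Thus \eqref{eq:parts} says that the transform of the sequence $|t|^{1/2}\nabla_tu$ is $2ip\,\F Ju$. Both $J$ and the gradient are bounded on $l^2(\mathcal V)$, and multiplication by $p$ is a closed operator. The identity therefore extends to all $u\in l^2(\mathcal V)$, and Theorem \ref{thm:bloch} gives
\[
\mathfrak k(u)=\int_{\R^d}4|p|^2\,|\F Ju|^2\,dp .
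\]
So the form is well defined, and it is a restriction of the closed form of $\F^*4|p|^2\F$.

\textbf{Step 3:} The domain is a core. Let $h\in C_c^\infty(\R^d)$, and put $u(v)=\pi^{-d/2}\int z(p)^vh(p)\,dp$. Averaging over the vertices of a tile gives $Ju=\F^*h$. If $v$ is a vertex of $t$, then
\[
\pi^{-d/2}z(p)^v=|t|^{-1/2}\phi_t(p)\prod_{j\in I(t)}(1\pm ip\cdot e_j)
\]
for suitable signs. So $|t|^{1/2}u(v)$ is the value at $t$ of one of finitely many sequences $\F^*(qh)$, where $q$ is a polynomial. These sequences are square-summable, and hence $u\in l^2(\mathcal V)$. Therefore $\F J\,l^2(\mathcal V)$ contains $C_c^\infty(\R^d)$, which is a form core for $4|p|^2$.
\end{proof}

\begin{remark}[Singular tilings]\label{rem:sing}
Suppose that $\gamma^{(k)}\to\gamma$ with each $\gamma^{(k)}$ regular, and that every face is eventually in or eventually out of $\T_{\gamma^{(k)}}$. The limit is a tiling $\T$, and up to translation every Penrose tiling arises in this way \cite{dB1}.

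Orthogonality passes to the limit. By Lemma \ref{lem:loc}, the expansion of $z_j^{\pm1}\phi_t$ uses a finite set of faces that is independent of $k$, so it passes to the limit too. Hence Theorem \ref{thm:bloch}(i) holds for $\T$. The later proofs use only this basis, the face-to-face property, and the fact that each choice of $d$ hyperplanes from distinct families gives one tile, $1$-close to their intersection. So Theorems \ref{thm:trans}--\ref{thm:fem} hold for $\T$ as well.\hfill$\boxtimes$
\end{remark}

\appendix
\section{A Routine for the Hopping Amplitudes}\label{app}

Step 2 of the proof of Theorem \ref{thm:bloch} computes the entries of $Z_j$, and hence of $H$, without any integration.

\medskip
\noindent\fbox{\parbox{0.96\textwidth}{
\textbf{Function} \texttt{Row}$(t,j)$

\textbf{Input:} a tile $t\in\T_\gamma$ and an index $j$.\qquad\textbf{Output:} the non-zero entries $Z_j(t,t')$.
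\begin{enumerate}
\item Set $s=1$. Give the face $t+\one_j$ the coefficient $1$, and all other faces the coefficient $0$.
\item In the grid of $\gamma+s\one_j$, decrease $s$ until $s=0$ or until a crossing with a non-zero coefficient meets another hyperplane.
\item At each such collision, replace the $d+1$ faces involved by the opposite facets of their cube, and multiply their coefficients by the matrix $R$ of Lemma \ref{lem:flip}. Return to step 2.
\item When $s=0$, return the coefficients.
\end{enumerate}
}}
\medskip

The linear combination represented by the coefficients is $z_j\phi_t$ throughout. By Lemma \ref{lem:loc} its support stays in a fixed ball, so the routine terminates. On the Penrose tiling only two matrices $R$ occur, with $(a_l)$ proportional to $(\tau,\tau,1)$ or to $(\tau,1,1)$.

\end{document}
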